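\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}

\begin{document}
\title{Tverberg Theorems by Continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use a continuation and regeneration scheme to prove Tverberg type theorems for every number of parts. If a matroid of rank $d+1$ has $b$ disjoint bases, then under any continuous map from its independence complex to $\R^d$ some $b-(d+1)^4$ disjoint bases have a common image point. This is optimal up to the additive term, whereas the best earlier bound had order $\sqrt b$. The same argument shows that the topological Tverberg conjecture and the B\'ar\'any--Larman conjecture hold up to additive errors depending only on $d$. The proofs rest on Brouwer's theorem and use no group actions.
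\end{abstract}

\section{Introduction}
\emph{Tverberg theory} looks for many disjoint faces of a simplicial complex whose images under a map to $\R^d$ share a point. For continuous maps the sharp results come from \emph{equivariant topology}. This needs an arithmetic condition on the number $r$ of faces, and good control of the space of all $r$-tuples of disjoint faces. Much less is known when either is missing. A clear instance is the problem of B\'ar\'any, Kalai and Meshulam~\cite{BKM}: if a matroid of rank $d+1$ has $b$ disjoint bases, how many disjoint independent sets must have a common image point? They proved the lower bound $\sqrt b/4$, and $b$ is an upper bound.

We will not consider all $r$-tuples at once. Instead we let a point $x$ move in $\R^d$ and follow a maximal packing of faces covering it. Here is the idea for $d=1$. Map the vertices $1,\dots,6$ of a simplex to the same numbers on the line and extend linearly. As maximal sets of disjoint edges covering $x$ we may take
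$$\emptyset\ \text{ for }x<1,\qquad \{16\}\ \text{ for }1<x<2,\qquad \{16,25\}\ \text{ for }2<x<3.$$
The edge $34$ stays unused and lies to the right of $x$. The same packings in reverse order work for $x>4$, where $34$ lies to the left of $x$. It cannot change sides without covering $x$, and at that moment we have three disjoint edges through one point. In general Brouwer's theorem replaces this last step. The difficulty is to choose packings at nearby points which leave the same vertices unused.

Our scheme for this resembles Jensen's tropical homotopy continuation~\cite{Jensen}. There each mixed cell is followed on its own and is exchanged when the coefficients cross a wall. The system is \emph{regenerated} one equation at a time, and a perturbation on nested scales makes all wall crossings generic. Here each face is followed on its own, the packing is regenerated one face at a time on decreasing scales, and at most $d$ walls pass through any point. The greedy removal of simplices around a point is classical, see~\cite{Birch}, and staggered covers are familiar from dimension theory~\cite{Ostrand}. For all $r,d\geq1$ and all continuous maps to $\R^d$ we find $r$ disjoint faces with a common image point
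\begin{itemize}
\item in a matroid of rank $d+1$ with $r+(d+1)^4$ disjoint bases (Theorem~\ref{thm:matroid}),
\item in a simplex of dimension $(r-1)(d+1)+d\binom{d+1}{2}$ (Theorem~\ref{thm:simplex}), and
\item among the rainbow faces on $d+1$ colour classes of size $r+\binom{d+1}{2}$ (Theorem~\ref{thm:colour}).
\end{itemize}
The first result settles the matroid problem in each dimension up to an additive constant. The other two are the topological Tverberg conjecture and the B\'ar\'any--Larman conjecture with errors independent of $r$. The errors in earlier bounds were unbounded in $r$. We do not prove the exact forms of these conjectures. The former is false in high dimensions and the latter remains open.

Sections~\ref{sec:tverberg} and~\ref{sec:topology} contain background. We then introduce packings (Section~\ref{sec:packings}) and follow them across walls (Algorithm~\ref{alg:regeneration}). Section~\ref{sec:continuation} turns this into a general intersection theorem, from which Section~\ref{sec:solving} derives the three results. We compare with the equivariant method in Section~\ref{sec:comparison} and close with open problems.

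\section{A Tverberg theory background}
\label{sec:tverberg}
This section fixes the problems. The theorems quoted in it serve only for comparison. We identify a finite simplicial complex $K$ with its geometric realisation, and a face with the closed simplex it spans. The $N$-dimensional simplex is denoted by $\Delta_N$.

\begin{definition}
An \emph{$r$-fold intersection} of a map $f:K\to\R^d$ consists of pairwise disjoint faces $\sigma_1,\dots,\sigma_r$ of $K$ with $f(\sigma_1)\cap\dots\cap f(\sigma_r)\neq\emptyset$.
\end{definition}

Tverberg~\cite{Tverberg} proved that every affine map $\Delta_{(r-1)(d+1)}\to\R^d$ has an $r$-fold intersection. A generic affine map on fewer vertices has none. Let $N(d,r)$ be the least $N$ such that every continuous map $\Delta_N\to\R^d$ has an $r$-fold intersection. The \emph{topological Tverberg conjecture} stated that $N(d,r)=(r-1)(d+1)$.

\begin{theorem}[\cite{BSS,Ozaydin,Volovikov}]
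\label{thm:primepower}
If $r$ is a prime power then $N(d,r)=(r-1)(d+1)$.
\end{theorem}

For every other $r\geq 2$ the equality fails when $d$ is large. This was deduced in~\cite{Frick,BFZ} from work of \"Ozaydin~\cite{Ozaydin} and of Mabillard and Wagner~\cite{MW}, by a reduction also found in~\cite{Gromov}.

In the coloured problem the vertices are divided into $d+1$ classes, and a face is \emph{rainbow} if it has at most one vertex in each class. Let $t(d,r)$ be the least class size which forces, for every continuous map, an $r$-fold intersection of rainbow faces. \v Zivaljevi\'c and Vre\'cica~\cite{ZV} showed that $t(d,r)$ is finite. B\'ar\'any and Larman~\cite{BL} conjectured that classes of size $r$ suffice for affine maps and proved this in the plane. The conjecture is still open, see~\cite{BB}.

\begin{theorem}[\cite{BMZ,Soberon}]
\label{thm:primes}
If $r+1$ or $r$ is a prime then $t(d,r)=r$.
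\end{theorem}

The $d$-skeleton of a simplex and the complex of rainbow faces are both independence complexes of matroids. Thus the problem of~\cite{BKM} is a common generalisation of the two settings.

\section{A topological background}
\label{sec:topology}
Besides Brouwer's fixed point theorem we need three standard facts. A space is \emph{$(d-1)$-connected} if it is non-empty and every continuous map to it from a sphere of dimension at most $d-1$ extends over the ball.

\begin{lemma}[Lebesgue]
\label{lem:lebesgue}
For every finite family of non-empty compact sets in $\R^d$ there is a $\delta>0$ such that any members which are all within distance $\delta$ of one point have a common point.
\end{lemma}
\begin{proof}
For a subfamily with empty intersection, the largest distance from $x$ to a member is a positive continuous function of $x$ which tends to infinity with $|x|$. It therefore has a positive minimum. Take $\delta$ below all these minima.
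\end{proof}

We call such a $\delta$ a \emph{Lebesgue distance} of the family.

\begin{lemma}[Carrier lemma, see~\cite{BjornerHandbook}]
\label{lem:carrier}
Let $T$ be a finite simplicial complex of dimension at most $d$. Suppose that each non-empty face $\tau$ of $T$ is assigned a $(d-1)$-connected subcomplex $C(\tau)$ of a complex $K$, with $C(\tau)\subseteq C(\tau')$ whenever $\tau\subseteq\tau'$. Then there is a continuous $g:T\to K$ with $g(\tau)\subseteq C(\tau)$ for all $\tau$.
\end{lemma}
\begin{proof}
Send each vertex $v$ to a point of $C(v)$ and proceed by increasing dimension. When $\tau$ is reached, its boundary is already mapped into $C(\tau)$, and this map extends over $\tau$.
\end{proof}

\begin{theorem}[see~\cite{BjornerMatroid}]
\label{thm:shellable}
The independence complex of a matroid of rank $d+1$ is shellable, and hence $(d-1)$-connected.
\end{theorem}

\section{Packings and selection rules}
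\label{sec:packings}
For the rest of the article we fix $r,d\geq1$ and put
$$e:=\binom{d+1}{2}.$$
Let $\E$ be a family of non-empty subsets of a finite set $V$. Its members are called \emph{cells}, and $K$ denotes the simplicial complex of all subsets of cells. For matroids it will be necessary to restrict which cell may be added to a packing next, so we allow for this from the start.

\begin{definition}
\label{def:rule}
A \emph{selection rule} assigns to each $\B\subseteq\E$ a family $\A(\B)\subseteq\E$ of \emph{available} cells such that:
\begin{itemize}
\item every cell in $\A(\B)$ is disjoint from every cell in $\B$, and
\item $\B\subseteq\B'$ implies $\A(\B')\subseteq\A(\B)$.
\end{itemize}
The subcomplex of $K$ formed by all subsets of cells in $\A(\B)$ is denoted by $K(\B)$.
\end{definition}

\begin{example}
\label{ex:disjoint}
The \emph{disjointness rule} lets $\A(\B)$ consist of all cells disjoint from $\bigcup\B$.
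\end{example}

\begin{definition}
\label{def:small}
Given a selection rule, a \emph{packing} of length $k\geq0$ is a sequence of cells $\sigma_1,\dots,\sigma_k$ with $\sigma_i\in\A(\{\sigma_1,\dots,\sigma_{i-1}\})$ for all $i$. A family $\B\subseteq\E$ is \emph{small} if:
\begin{itemize}
\item it does not contain $r$ pairwise disjoint cells, and
\item all but at most $e$ of its cells occur in one packing of length at most $r-1$.
\end{itemize}
\end{definition}

The cells of a packing are pairwise disjoint. The $e$ exceptional cells in a small family will be those which are in the course of being exchanged.

\begin{lemma}
\label{lem:small}
Let $\B$ be small. Then every subfamily of $\B$ is small and $|\B|\leq r-1+e$. If no cell has more than $d+1$ elements, then $|\bigcup\B|\leq(r-1)(d+1)+de$.
\end{lemma}
\begin{proof}
The first two claims are immediate. For the third, extend the cells of $\B$ which occur in the packing to a maximal family of pairwise disjoint cells of $\B$. This family has at most $r-1$ members. Each of the at most $e$ other cells of $\B$ meets one of them, and so contributes at most $d$ further elements.
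\end{proof}

\section{Following packings across walls}
\label{sec:walls}
Let $f:K\to\R^d$ be continuous and let $X$ be a closed cube containing $f(K)$. We say that a cell $\sigma$ \emph{covers} $x$ if $x\in f(\sigma)$. Throughout this section we fix a selection rule and assume that
\begin{equation}
\label{eq:assumption}
\text{no point is covered by $r$ pairwise disjoint cells.}
\end{equation}
Let $\varepsilon$ be a Lebesgue distance of the sets $f(\sigma)$, $\sigma\in\E$. Then
\begin{equation}
\label{eq:robust}
\text{no point is within distance $\varepsilon$ of the images of $r$ pairwise disjoint cells.}
\end{equation}
We want a small family $\B(x)$, depending semicontinuously on $x$, such that no cell in $\A(\B(x))$ covers $x$. Running one fixed greedy procedure at every point does not achieve this.

\begin{example}
Let $\sigma_1,\dots,\sigma_n$ be cells of which exactly the consecutive ones intersect. Suppose that all of them cover the points on one side of a wall, and all but $\sigma_1$ cover those on the other side. Taking them greedily in order gives the odd cells on the first side and the even cells on the second. One wall has changed the entire packing.
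\end{example}

We therefore fix the first cell over all of $X$, then the second, and so on. Where an earlier cell is being exchanged, the new cell avoids both the old one and its replacement. In the algorithm a \emph{box} is a product of $d$ bounded open intervals.

\begin{algorithm}[Regeneration]$ $\label{alg:regeneration}\\
{\bf Input:} A selection rule $\A$ and a map $f:K\to X$ satisfying~(\ref{eq:assumption}).\\
{\bf Output:} Finitely many compact terminal regions $R$ which cover $X$, each with a family $\B_R\subseteq\E$.
\begin{itemize}
\item Let $X_1:=X$.
\item For each round $i=1,\dots,r$:
\begin{itemize}
\item Let $\delta_i\leq\varepsilon/2$ be a Lebesgue distance of the regions of all earlier rounds.
\item Cover $X_i$ by boxes $Q_1,\dots,Q_n$ of diameter at most $\delta_i$, such that no two boxes of rounds $1,\dots,i$ have facets in a common hyperplane.
\item The regions of round $i$ are the non-empty sets among
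$$(X_i\cap\overline{Q_j})\setminus(Q_1\cup\dots\cup Q_{j-1}),\qquad j=1,\dots,n.$$
\item For each region $R$ of round $i$:
\begin{itemize}
\item Let $\B_R:=\{\sigma_S: S\text{ is an active region of an earlier round, }S\cap R\neq\emptyset\}$.
\item If some $\sigma\in\A(\B_R)$ covers a point of $R$, declare $R$ active and let $\sigma_R$ be such a cell. Otherwise declare $R$ terminal.
\end{itemize}
\item Let $X_{i+1}$ be the union of the active regions of round $i$.
\end{itemize}
\item Return the terminal regions $R$ and their families $\B_R$.
\end{itemize}
\end{algorithm}

By induction all regions and all $X_i$ are compact, and $X_{i+1}\subseteq X_i$. The required boxes are obtained from any finite cover of $X_i$ by sufficiently small boxes by enlarging each a little. If $X_i$ is empty we use no boxes. The regions of round $i$ cover $X_i$, since a point lies in the region of the first box containing it. Regions coming from different boxes are counted as different, even if they are equal as sets.

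\subsection{Generic walls}
The boundaries of the boxes play the role of walls. Their general position bounds the number of simultaneous exchanges, however many rounds there are.

\begin{lemma}
\label{lem:generic}
Every point lies in at most $i+d$ regions of rounds $1,\dots,i$.
\end{lemma}
\begin{proof}
Consider the regions of one round which contain $x$, ordered as their boxes. If $Q$ is the box of one of them other than the last, then $x\in\overline Q$, and $x\notin Q$ because $x$ lies in a later region. Thus, with at most one exception per round, each region containing $x$ comes from a box with $x$ on its boundary. Such a box has a facet in one of the $d$ hyperplanes through $x$ orthogonal to a coordinate axis. Each of these hyperplanes contains a facet of at most one box.
\end{proof}

\begin{lemma}
\label{lem:path}
Let $x\in X$ and let $k$ be the largest index with $x\in X_k$. There are active regions $S_1,\dots,S_{k-1}$ containing $x$, with $S_j$ from round $j$, and $\sigma_{S_1},\dots,\sigma_{S_{k-1}}$ is a packing. Moreover $k\leq r$, and $x$ lies in a terminal region of round $k$.
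\end{lemma}
\begin{proof}
The region $S_j$ exists because $x\in X_{j+1}$. All the $S_j$ contain $x$, so $\B_{S_j}\supseteq\{\sigma_{S_1},\dots,\sigma_{S_{j-1}}\}$. Hence
$$\sigma_{S_j}\in\A(\B_{S_j})\subseteq\A(\{\sigma_{S_1},\dots,\sigma_{S_{j-1}}\}),$$
and we have a packing. Since $f(\sigma_{S_j})$ meets $S_j$, it is within distance $\delta_j$ of $x$. By~(\ref{eq:robust}) we get $k-1<r$. Some region of round $k$ contains $x$, and it is terminal because $x\notin X_{k+1}$.
\end{proof}

\subsection{Where terminal regions meet}
Neighbouring points may become terminal in different rounds. For $x\in X$ we collect all the relevant cells in
$$\B(x):=\bigcup\{\B_R: R\text{ is a terminal region containing }x\}.$$

\begin{proposition}
\label{prop:small}
For every $x\in X$ the family $\B(x)$ is small, and no cell in $\A(\B(x))$ covers $x$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:path} some terminal region $R$ contains $x$. We have $\A(\B(x))\subseteq\A(\B_R)$, and no cell in the latter family covers a point of $R$. This proves the second claim.

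Each cell of $\B(x)$ has the form $\sigma_S$, where $f(\sigma_S)$ meets $S$ and $S$ meets a region containing $x$. Regions have diameter at most $\varepsilon/2$, so $f(\sigma_S)$ is within distance $\varepsilon$ of $x$. By~(\ref{eq:robust}) the first condition of Definition~\ref{def:small} holds.

For the second condition let $k$ and $S_1,\dots,S_{k-1}$ be as in Lemma~\ref{lem:path}. Let $i_0<i_1<\dots<i_p=k$ be the rounds having a terminal region which contains $x$. For $0\leq s\leq p$ let $\NN_s$ be the set of regions of rounds $1,\dots,i_s-1$ within distance $\delta_{i_s}$ of $x$. By the choice of $\delta_{i_s}$ these regions have a common point. Lemma~\ref{lem:generic}, applied at that point, gives
$$|\NN_s|\leq i_s-1+d.$$
The set $\NN_s$ contains the active regions $S_1,\dots,S_{i_s-1}$. It also contains a terminal region from each of the $s$ rounds $i_0,\dots,i_{s-1}$. Therefore $s\leq d$, and $\NN_s$ contains at most $d-s$ further active regions.

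A terminal region $R\ni x$ of round $i_s$ has diameter at most $\delta_{i_s}$. So every region of an earlier round which meets $R$ belongs to $\NN_s$, and
$$\B_R\subseteq\{\sigma_S:S\in\NN_s\text{ is active}\}.$$
Summing over $s$, at most $d+(d-1)+\dots+0=e$ cells of $\B(x)$ lie outside the packing $\sigma_{S_1},\dots,\sigma_{S_{k-1}}$. This packing has length at most $r-1$.
\end{proof}

\section{The continuation theorem}
\label{sec:continuation}
We can now state the general result. Its hypothesis concerns only what is left of $K$ after a small family has been removed.

\begin{theorem}
\label{thm:main}
Suppose that $\E$ has a selection rule for which $K(\B)$ is $(d-1)$-connected for every small family $\B$. Then every continuous map $f:K\to\R^d$ has an $r$-fold intersection consisting of cells.
\end{theorem}
\begin{proof}
Assume not. Then~(\ref{eq:assumption}) holds and we run Algorithm~\ref{alg:regeneration}. Choose a triangulation $T$ of $X$ in which all simplices have diameter less than a Lebesgue distance of the terminal regions. For a non-empty face $\tau$ of $T$ let $\operatorname{st}(\tau)$ be the union of the closed simplices containing $\tau$, and put
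$$\B_\tau:=\bigcup_{x\in\operatorname{st}(\tau)}\B(x).$$
All terminal regions meeting $\operatorname{st}(\tau)$ are within the Lebesgue distance of a vertex of $\tau$, so they have a common point $z$. Hence $\B_\tau\subseteq\B(z)$, and $\B_\tau$ is small by Proposition~\ref{prop:small} and Lemma~\ref{lem:small}. Thus $C(\tau):=K(\B_\tau)$ is $(d-1)$-connected.

If $\tau\subseteq\tau'$ then $\operatorname{st}(\tau')\subseteq\operatorname{st}(\tau)$, so $\B_{\tau'}\subseteq\B_\tau$ and $C(\tau)\subseteq C(\tau')$. Lemma~\ref{lem:carrier} gives a continuous $g:X\to K$ with $g(\tau)\subseteq C(\tau)$. For $x\in\tau$ we have $\B(x)\subseteq\B_\tau$, and therefore
$$g(x)\in K(\B(x))\qquad\text{for all }x\in X.$$
By Brouwer's theorem $f\circ g:X\to X$ has a fixed point $x$. The point $g(x)$ lies in a cell $\sigma\in\A(\B(x))$, and $\sigma$ covers $f(g(x))=x$. This contradicts Proposition~\ref{prop:small}.
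\end{proof}

\section{Solving Tverberg problems}
\label{sec:solving}
It remains to choose cells and selection rules. For the first two problems the disjointness rule of Example~\ref{ex:disjoint} is enough.

\subsection{Simplices}
\begin{theorem}
\label{thm:simplex}
For all $r,d\geq1$ we have $N(d,r)\leq(r-1)(d+1)+d\binom{d+1}{2}$.
\end{theorem}
\begin{proof}
Let $V$ have $(r-1)(d+1)+de+1$ elements. Take as cells all non-empty subsets with at most $d+1$ elements, and use the disjointness rule. If $\B$ is small, then $V\setminus\bigcup\B$ is non-empty by Lemma~\ref{lem:small}. The complex $K(\B)$ is the $d$-skeleton of the simplex on this set and is $(d-1)$-connected. Apply Theorem~\ref{thm:main} to the restriction of the given map to $K$.
\end{proof}

\subsection{Colour classes}
\begin{theorem}
\label{thm:colour}
For all $r,d\geq1$ we have $t(d,r)\leq r+\binom{d+1}{2}$.
\end{theorem}
\begin{proof}
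Let each of the $d+1$ classes have $r+e$ vertices. Take as cells the sets with exactly one vertex in each class, and use the disjointness rule. A small family $\B$ has at most $r-1+e$ cells, so it misses a vertex of every class. Thus $K(\B)$ is the independence complex of a partition matroid of rank $d+1$. Apply Theorems~\ref{thm:shellable} and~\ref{thm:main}.
\end{proof}

\subsection{Matroids}
For a general matroid the disjointness rule is too generous. The complement of a hyperplane may have only $b$ elements, and one basis may use $d+1$ of them. The rank of the unused elements could then drop after about $b/(d+1)$ steps. Our rule will prevent this: once too many unused elements lie in a flat, every later basis must span that flat.

Put $m:=d+1$ and $c:=(e+1)m$. Let $M$ be a matroid of rank $m$ whose ground set $V$ is the disjoint union of $b\geq r+m^4$ bases, and let $\rho$ be its rank function. The cells are the bases of $M$. For $\B\subseteq\E$ with union $B$ we define
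$$\varphi_\B(t):=(b-|\B|)\,t+c\,t(m-t),$$
and for each flat $F$ the \emph{surplus}
$$s_\B(F):=|F\setminus B|-\varphi_\B(\rho(F)).$$
We call $F$ \emph{crowded} for $\B$ if $s_\B(F)\geq0$. Let $\A(\B)$ be the set of bases $\sigma$ disjoint from $B$ such that $|\sigma\cap F|=\rho(F)$ for every crowded flat $F$.

For a basis $\sigma\notin\B$ we have
\begin{equation}
\label{eq:increment}
s_{\B\cup\{\sigma\}}(F)-s_\B(F)=\rho(F)-|(\sigma\cap F)\setminus B|\in\{0,1,\dots,m\}.
\end{equation}
In particular a crowded flat stays crowded as $\B$ grows, so $\A$ is a selection rule.

\begin{lemma}
\label{lem:surplus}
If $\B$ is small then $s_\B(F)<c$ for every flat $F$.
\end{lemma}
\begin{proof}
Since $V$ is a union of $b$ bases, $|F|\leq b\rho(F)$ and $s_\emptyset(F)\leq0$. Add the cells of a packing one at a time. If $F$ is crowded before a step, the increment~(\ref{eq:increment}) is zero by the definition of $\A$. Otherwise the surplus is at most $-1$ before the step and at most $m-1$ after it. Hence it never exceeds $m-1$. Adding $e$ arbitrary bases raises it to at most $m-1+em=c-1$. By~(\ref{eq:increment}), passing to a subfamily does not increase it.
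\end{proof}

The next lemma is an uncrossing argument of the usual kind~\cite{Edmonds}. The concave term in $\varphi_\B$ was included to make it work.

\begin{lemma}
\label{lem:chain}
Let $\B$ be small with union $B$. Then every crowded flat $F$ is spanned by $F\setminus B$, and the crowded flats form a chain.
\end{lemma}
\begin{proof}
We write $\varphi$ and $s$ for $\varphi_\B$ and $s_\B$. As $m\geq2$ we have $e+1\leq m^2/2$. Lemma~\ref{lem:small} then gives
$$b-|\B|\geq m^4+1-e\geq m^4/2\geq cm.$$
Consequently, for $t=0,\dots,m-1$,
\begin{equation}
\label{eq:steep}
\varphi(t+1)-\varphi(t)=b-|\B|+c(m-2t-1)\geq c.
\end{equation}

Let $F$ be crowded and let $G\subseteq F$ be the closure of $F\setminus B$. Then $G\setminus B=F\setminus B$. If $\rho(G)<\rho(F)$, then~(\ref{eq:steep}) gives $s(G)\geq s(F)+c\geq c$, contrary to Lemma~\ref{lem:surplus}. Hence $G=F$.

Suppose now that $F$ and $F'$ are incomparable crowded flats of ranks $i$ and $j$. Let $H$ be the closure of $F\cup F'$, and put $q:=\rho(H)$ and $p:=i+j-q$. Then $q>\max(i,j)$, and $\rho(F\cap F')\leq p$ by submodularity. We get
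\begin{align*}
|(F\cap F')\setminus B|+|H\setminus B|
&\geq|F\setminus B|+|F'\setminus B|\\
&\geq\varphi(i)+\varphi(j)\\
&=\varphi(p)+\varphi(q)+2c(q-i)(q-j)\\
&\geq\varphi(\rho(F\cap F'))+\varphi(q)+2c,
\end{align*}
where the last step uses~(\ref{eq:steep}). Thus $s(F\cap F')+s(H)\geq2c$, again contradicting Lemma~\ref{lem:surplus}.
\end{proof}

\begin{theorem}
\label{thm:matroid}
Let $M$ be a matroid of rank $d+1$ with $b\geq r+(d+1)^4$ pairwise disjoint bases. For every continuous map $f$ from the independence complex of $M$ to $\R^d$ there are pairwise disjoint bases $\sigma_1,\dots,\sigma_r$ with $f(\sigma_1)\cap\dots\cap f(\sigma_r)\neq\emptyset$.
\end{theorem}
\begin{proof}
Restrict $M$ to the union $V$ of the $b$ bases and use the rule above. Let $\B$ be small with union $B$. There are no loops, so $\emptyset$ is a flat, and its surplus is $0$. The flat $V$ is crowded as well, because $|V\setminus B|\geq(b-|\B|)m$. By Lemma~\ref{lem:chain} the crowded flats are
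$$\emptyset=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_l=V,$$
and $W_i:=F_i\setminus B$ has rank $\rho(F_i)$. Thus $\A(\B)$ consists of the sets $\sigma\subseteq W_l$ for which $\sigma\cap W_i$ is a basis of $M|W_i$ for every $i$. These are exactly the bases of the matroid
$$\bigoplus_{i=1}^l\,(M|W_i)/W_{i-1},$$
whose rank is $d+1$. By Theorem~\ref{thm:shellable} the complex $K(\B)$ is $(d-1)$-connected, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}
A union of $b$ disjoint bases has $b(d+1)$ elements, so a generic affine map on it has no $(b+1)$-fold intersection. The optimal number of parts in the problem of~\cite{BKM} therefore lies between $b-(d+1)^4$ and $b$.
\end{remark}

\section{The equivariant method}
\label{sec:comparison}
The method behind Theorems~\ref{thm:primepower} and~\ref{thm:primes} lets a group permute the $r$ parts. For other values of $r$, bounds are obtained by passing to the next value to which the method applies. This gives $N(d,r)\leq(q-1)(d+1)$ with $q$ the least prime power which is at least $r$, and similarly for $t(d,r)$. The errors are governed by gaps between primes or prime powers. These gaps are $O(r^{0.525})$ by~\cite{BHP}, but they are unbounded. The bound $N(d,r)\leq r(d+1)-1$ was announced in~\cite{FS}. To our knowledge that proof was later withdrawn, and we do not use it.

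Prime powers have density zero. For each fixed $d$, Theorems~\ref{thm:simplex} and~\ref{thm:colour} therefore improve on the bounds derived from Theorems~\ref{thm:primepower} and~\ref{thm:primes} for all $r$ outside a set of density zero. For instance they give $N(2,20)\leq63$ in place of $66$, and $t(3,114)\leq120$ in place of $126$. When $r$ is small compared with $d$ the earlier bounds remain better.

An error growing with $d$ cannot be avoided in Theorem~\ref{thm:simplex}. Avvakumov, Karasev and Skopenkov~\cite{AKS} showed that
$$N(d,r)\geq(d+1)r-r\left\lceil\frac{d+2}{r+1}\right\rceil-1$$
when $r\geq2$ is not a prime power. For $r=6$ this exceeds $(r-1)(d+1)$ by $d/7-O(1)$.

For matroids the loss in earlier work has a different source. The bound $\sqrt b/4$ of~\cite{BKM} comes from an estimate for the connectivity of the $r$-fold deleted join. Blagojevi\'c, Haase and Ziegler~\cite{BHZ} showed that deleted joins of matroids can be less connected than had been conjectured. They also improved the bound, but for rank $d+1$ it remained of order $\sqrt b$. Theorem~\ref{thm:main} never forms the deleted join. It only asks for connectivity up to dimension $d-1$, whatever the value of $r$.

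\section{Future directions and open problems}
The following questions remain.
\begin{itemize}
\item The quantity $\sup_r\,(N(d,r)-(r-1)(d+1))$ is now known to lie between $d/7-O(1)$ and $d^2(d+1)/2$. What is its order of growth?
\item Can the number $\binom{d+1}{2}$ of exceptional cells in Proposition~\ref{prop:small} be lowered to $d$?
\item Is $N(d,r)=(r-1)(d+1)$ for fixed $d$ and all sufficiently large $r$? In the plane we have $3r-3\leq N(2,r)\leq3r+3$.
\item For an affine map one could place the walls along the facets of the simplices being followed. Does this reduce the error in Theorem~\ref{thm:colour}?
\item Is there an absolute constant $\gamma>0$ such that $b$ disjoint bases always force an intersection of at least $\gamma b$ independent sets, also when $b<(d+1)^4$?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AKS} S.~Avvakumov, R.~Karasev and A.~Skopenkov. Stronger counterexamples to the topological Tverberg conjecture. \emph{Combinatorica}, 43:717--727, 2023.
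\bibitem{BHP} R.~C. Baker, G.~Harman and J.~Pintz. The difference between consecutive primes, II. \emph{Proc. London Math. Soc.}, 83:532--562, 2001.
\bibitem{BKM} I.~B\'ar\'any, G.~Kalai and R.~Meshulam. A Tverberg type theorem for matroids. In \emph{A Journey Through Discrete Mathematics}, pages 115--121. Springer, 2017.
\bibitem{BL} I.~B\'ar\'any and D.~G. Larman. A colored version of Tverberg's theorem. \emph{J. London Math. Soc.}, 45:314--320, 1992.
\bibitem{BSS} I.~B\'ar\'any, S.~B. Shlosman and A.~Sz\H{u}cs. On a topological generalization of a theorem of Tverberg. \emph{J. London Math. Soc.}, 23:158--164, 1981.
\bibitem{Birch} B.~J. Birch. On $3N$ points in a plane. \emph{Proc. Cambridge Philos. Soc.}, 55:289--293, 1959.
\bibitem{BjornerMatroid} A.~Bj\"orner. The homology and shellability of matroids and geometric lattices. In \emph{Matroid Applications}, pages 226--283. Cambridge University Press, 1992.
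\bibitem{BjornerHandbook} A.~Bj\"orner. Topological methods. In \emph{Handbook of Combinatorics}, pages 1819--1872. Elsevier, 1995.
\bibitem{BB} M.~Blagojevi\'c and P.~V.~M. Blagojevi\'c. The number of Tverberg partitions beyond prime powers. arXiv:2610.32086, 2026.
\bibitem{BFZ} P.~V.~M. Blagojevi\'c, F.~Frick and G.~M. Ziegler. Barycenters of polytope skeleta and counterexamples to the topological Tverberg conjecture, via constraints. \emph{J. Eur. Math. Soc.}, 21:2107--2116, 2019.
\bibitem{BHZ} P.~V.~M. Blagojevi\'c, A.~Haase and G.~M. Ziegler. Tverberg-type theorems for matroids: a counterexample and a proof. \emph{Combinatorica}, 39:477--500, 2019.
\bibitem{BMZ} P.~V.~M. Blagojevi\'c, B.~Matschke and G.~M. Ziegler. Optimal bounds for the colored Tverberg problem. \emph{J. Eur. Math. Soc.}, 17:739--754, 2015.
\bibitem{Edmonds} J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and their Applications}, pages 69--87. Gordon and Breach, 1970.
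\bibitem{Frick} F.~Frick. Counterexamples to the topological Tverberg conjecture. \emph{Oberwolfach Reports}, 12:318--321, 2015.
\bibitem{FS} F.~Frick and P.~Sober\'on. The topological Tverberg problem beyond prime powers. arXiv:2005.05251, 2020.
\bibitem{Gromov} M.~Gromov. Singularities, expanders and topology of maps. Part 2. \emph{Geom. Funct. Anal.}, 20:416--526, 2010.
\bibitem{Jensen} A.~N. Jensen. Tropical homotopy continuation. arXiv:1601.02818, 2016.
\bibitem{MW} I.~Mabillard and U.~Wagner. Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems. arXiv:1508.02349, 2015.
\bibitem{Ostrand} P.~A. Ostrand. Dimension of metric spaces and Hilbert's problem 13. \emph{Bull. Amer. Math. Soc.}, 71:619--622, 1965.
\bibitem{Ozaydin} M.~\"Ozaydin. Equivariant maps for the symmetric group. Preprint, University of Wisconsin--Madison, 1987.
\bibitem{Soberon} P.~Sober\'on. The topological B\'ar\'any--Larman conjecture for prime numbers. arXiv:2609.37876, 2026.
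\bibitem{Tverberg} H.~Tverberg. A generalization of Radon's theorem. \emph{J. London Math. Soc.}, 41:123--128, 1966.
\bibitem{Volovikov} A.~Yu. Volovikov. On a topological generalization of the Tverberg theorem. \emph{Math. Notes}, 59:324--326, 1996.
\bibitem{ZV} R.~T. \v Zivaljevi\'c and S.~T. Vre\'cica. The colored Tverberg's problem and complexes of injective functions. \emph{J. Combin. Theory Ser. A}, 61:309--318, 1992.
\end{thebibliography}
\end{document}
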